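# Hermitian-Yang-Mills equations and the optimal positivity threshold of ample vector bundles on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** An ample vector bundle $E$ on a projective surface need not be Griffiths positive. We determine by how much it can fail: $E\otimes(\det E)^t$ is always Griffiths positive for $t=(\sqrt3-1)/2$, and in each rank $r\ge2$ no smaller exponent works. An ample bundle of rank two on a surface is itself Griffiths positive if $c_1^2>2c_2$, and dual Nakano positive if $c_1^2>3c_2$. Both constants are optimal. The proofs combine a coupled system of Hermitian-Yang-Mills type with a Nakai-Moishezon criterion for curvature positivity that holds in every dimension.

**Keywords.** Ample vector bundle, Griffiths positivity, dual Nakano positivity, positivity threshold, Hermitian-Yang-Mills equation, vortex equation.

**MSC Classification 2020.** 32J25, 53C07, 14J60

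## 1. Introduction

Let $E$ be a holomorphic vector bundle of rank $r$ over a complex projective manifold $X$ of dimension $n$. Griffiths [Gri69] conjectured that $E$ has a Hermitian metric of positive curvature as soon as it is ample. We will work on the dual bundle $F=E^*$ and allow a twist by a closed real $(1,1)$-form $\theta$. Given a metric $H$ on $F$, with Chern curvature $\Theta_{F,H}=i\nabla^2$, put

$$R=\theta\otimes\mathrm{Id}-\Theta_{F,H}=i\sum R_{j\bar k}\,dz_j\wedge d\bar z_k,\qquad \widetilde R(u)=\sum_{j,k}\langle R_{j\bar k}u_j,u_k\rangle_H \tag{1.1}$$

for $u=\sum\partial/\partial z_j\otimes u_j\in T_X\otimes F$. The twisted bundle $E\langle\theta\rangle$ is *dual Nakano positive* ($N^*$-positive) if, for some smooth $H$, one has $\widetilde R(u)>0$ for all $u\ne0$. It is *Griffiths positive* ($G$-positive) if this holds for all decomposable $u\neq0$. These properties depend only on the class of $\theta$. We identify $\alpha\in N^1(X)_{\mathbb R}$ with the de Rham class $2\pi\alpha$.

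When $\det E$ is ample, Demailly [Dem22] introduced the thresholds

$$\tau_P(E)=\inf\{t\in\mathbb R\;;\ E\langle t\,c_1(E)\rangle\text{ is }P\text{-positive}\},\qquad P=G,\ N^*. \tag{1.2}$$

The bundle $E\langle t\,c_1(E)\rangle$, formally $E\otimes(\det E)^t$, is $P$-positive exactly when $t>\tau_P(E)$. The conjecture of Griffiths thus asserts that $\tau_G(E)<0$ for ample $E$.

In [Dem21], Demailly proposed a Hermitian-Yang-Mills system that starts from a large twist and decreases it while preserving dual Nakano positivity. His Theorems 2.11 and 2.17 establish ellipticity and short time existence, and a solution on the whole time interval would give $\tau_{N^*}(E)<0$. On curves the conjecture is true [Ume73], [CaF90], and Murakami [Mur25] has carried out this program.

The situation changes in dimension two. The cotangent bundle of a compact ball quotient is ample but not dual Nakano positive [LSY13], [Dem22]. The Griffiths conjecture itself was recently disproved by Du and Xie [DuX26a] on an abelian surface, in [OAI26] on $\mathbb P^1\times\mathbb P^1$, and by Liu and Wan [LiW26] on Hirzebruch surfaces. In the positive direction, ample bundles satisfy $\tau_G<1$ by Berndtsson [Ber09] and Mourougane-Takayama [MoT07], and $\tau_{N^*}<1$ by [LSY13, Corollary 4.12]. To our knowledge, no better general bound has been obtained in any dimension $n\ge2$. This leaves the following problem.

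**1.3. Question.** *How large can the thresholds of an ample vector bundle be?*

We answer it completely in dimension two. Put $\gamma=\frac{\sqrt3-1}{2}=0.366\ldots$, the positive root of $2\gamma^2+2\gamma=1$.

**1.4. Theorem.** (a) *If $E$ is an ample vector bundle of any rank on a projective surface, then $E\langle\gamma\,c_1(E)\rangle$ is Griffiths positive.*

(b) *For each $r\ge2$, as $E$ ranges over the ample bundles of rank $r$ on projective surfaces,*
$$\sup\tau_G(E)=\gamma,\qquad \sup\tau_{N^*}(E)=1.$$

The upper bound for $\tau_{N^*}$ is the known one quoted above; our method gives another proof of it on surfaces. We also obtain the conclusions sought by Griffiths and Demailly, without any twist, under optimal conditions on the Chern numbers.

**1.5. Theorem.** *Let $E$ be an ample vector bundle of rank two on a projective surface.*

(a) *If $c_1(E)^2>2c_2(E)$, then $E$ is Griffiths positive.*

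(b) *If $c_1(E)^2>3c_2(E)$, then $E$ is dual Nakano positive.*

*Neither constant can be replaced by a smaller one.*

In higher dimension we do not determine the supremum of $\tau_G$, but we show that $\gamma$ is no longer a bound.

**1.6. Theorem.** *For $n$ even and $r\ge2$, the supremum of $\tau_G(E)$ over ample bundles of rank $r$ on $n$-dimensional projective manifolds is at least $\frac{n}{2(n+2)}$. Hence the best bound independent of the dimension lies in $[\frac12,1]$.*

Our approach does not use the continuity method. If positivity fails, the Hahn-Banach theorem produces a dual object. We use that object as the right hand side of a Hermitian-Yang-Mills system, and the solution leads to a contradiction.

For line bundles, this strategy goes back to Buchdahl [Buc99] and Lamari [Lam99]; see also Chiose [Chi16]. The description of the obstruction to Griffiths positivity as a measure appears in Du-Xie [DuX26b]. Our system is a case of the quiver vortex equations of Álvarez-Cónsul and García-Prada [AlG03], and is close to the prescribed Hermitian-Yang-Mills tensor equation of Wang-Yang-Yau [WYY26]. The inequality $c_1^2>2c_2$ also occurs in the ampleness criterion of Schneider-Tancredi [ScT85] and in Pingali's vector bundle Monge-Ampère equation [Pin20].

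Section 2 reduces positivity to the existence of singular Hermitian forms on subbundles. Section 3 constructs these forms on surfaces. Section 4 contains the examples.

## 2. A criterion of Nakai-Moishezon type

In this section $n$ is arbitrary. Let $\Gamma\subset T_X\otimes F$ be the set of decomposable tensors if $P=G$, and of all tensors if $P=N^*$. Fix a reference metric $H_0$ on $F$. For a metric $H$ and $(u,w)\in(T_X\otimes F)\oplus F$, set

$$\mathcal L_\theta H(u,w)=\Big|w+\sum_j(\nabla^H_j-\nabla^{H_0}_j)u_j\Big|_H^2+\widetilde R(u). \tag{2.1}$$

Take local coordinates and a holomorphic frame. After adding to $w$ a linear function of $u$ that does not depend on $H$, this becomes

$$\mathcal L_\theta H(u,w)=H(w,w)+2\operatorname{Re}\sum_j\partial_jH(u_j,w)+\sum_{j,k}(\partial_j\bar\partial_kH+\theta_{j\bar k}H)(u_j,u_k). \tag{2.2}$$

Thus $\mathcal L_\theta$ is linear in $H$, and extends to all Hermitian forms with distribution coefficients. For a smooth real function $g$, with $\partial g\cdot u=\sum\partial_jg\;u_j$, we have

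$$\mathcal L_\theta(e^gH)(u,w)=e^g\,\mathcal L_{\theta+i\partial\bar\partial g}H\,(u,\,w+\partial g\cdot u). \tag{2.3}$$

**2.4. Definition.** *A Hermitian form $H$ with distribution coefficients is $\theta$-psh (relative to $P$) if $\mathcal L_\theta H(u,w)\ge0$ for all smooth local sections $(u,w)$ with $u\in\Gamma$.*

If $\theta=i\partial\bar\partial\varphi$ locally, this means that $\widehat H=e^\varphi H$ is $0$-psh. By (2.2), the latter condition has constant coefficients and is preserved by convolution. It implies that $\widehat H(v,v)$ is nonnegative and plurisubharmonic on the total space, and is equivalent to this when $P=G$. So $H$ is a locally bounded semipositive form, and $\log\widehat H(v,v)$ is plurisubharmonic by homogeneity. We stress that $H$ may be degenerate everywhere.

Two further properties follow by convolution and (2.3). First, $\theta$-psh forms pull back under holomorphic bundle maps. Second, if $g$ is quasi-psh and $\theta'-\theta+i\partial\bar\partial g\ge0$, then $e^gH$ is $\theta'$-psh. In particular, the existence of a nonzero $\theta$-psh form persists when a pseudoeffective class is added to $\theta$.

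The next result is modelled on the Demailly-Păun criterion [DeP04]. The use of convolution away from a Lelong level set is inspired by Chen [Che21].

**2.5. Theorem.** *Let $\omega$ be the curvature form of a positive line bundle on $X$, and let $t\in\mathbb R$. Then $E\langle t\omega\rangle$ is $P$-positive if and only if the following holds.*

*For every irreducible subvariety $Y\subset X$ of positive dimension, and every nonzero algebraic subbundle $S$ of $F$ over a dense Zariski open subset of $Y$, there are $t'<t$ and a resolution $\pi:\widetilde Y\to Y$ such that $S$ extends to a subbundle of $\pi^*F$ carrying a nonzero $t'\pi^*\omega$-psh form.*

*Proof.* Necessity follows by restricting a smooth metric. Conversely, assume the condition, and suppose that $E\langle t\omega\rangle$ is not $P$-positive. Write $\mathcal L=\mathcal L_{t\omega}$, and let $\Sigma$ be the compact set of pairs $(u,w)$ with $u\in\Gamma$ and $|u|^2+|w|^2=1$. By (2.1), no smooth form $H$ has $\mathcal LH>0$ on $\Sigma$. The Hahn-Banach theorem gives a probability measure $\mu$ on $\Sigma$ with

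$$\int\mathcal LH\,d\mu=0\qquad\text{for all smooth Hermitian forms }H. \tag{2.6}$$

Let $A$ be the Zariski closure of the projection of $\operatorname{Supp}\mu$ to $X$. It is not finite, since one can arrange $\mathcal LH>0$ over finitely many points. Let $Y$ be a component of $A$ of dimension $p>0$.

Say that an algebraic subbundle $S$ of $F$, defined over a dense Zariski open subset of $Y$, *carries* $\mu$ if there is a hypersurface $Z\not\supset Y$ of $X$ such that almost every point of $\Sigma$ over $X\setminus Z$ lies over $Y$ and has $u\in T_X\otimes S$. The bundle $F|_Y$ carries $\mu$. Choose such an $S$ of least rank. We are free to enlarge $Z$, so we assume that $U=Y\setminus Z$ is smooth and that $S$ is defined on $U$.

*Step 1: $\mu$ is tangent to $S$.* Use local coordinates and a frame adapted to $U$ and $S$. Let $\chi\ge0$ be a cut-off function supported in the chart and away from $Z$. Apply (2.6) to $\chi|z_j|^2H_0$, where $z_j$ vanishes on $Y$, and to $\chi|\ell|^2$, where $\ell$ is a fibre coordinate vanishing on $S$. By (2.2), the integrands are almost everywhere $\chi|u_j|^2$ and $\chi|\ell(w)|^2$. Hence $u\in T_Y\otimes S$ and $w\in S$ almost everywhere over $X\setminus Z$.

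If $S=0$, this forces $\mu$ to vanish over $X\setminus Z$, contrary to $Y\not\subset Z$. So $S\ne0$. Moreover, at these points $\mathcal LH$ depends only on the restriction of $H$ to $S$. Therefore (2.6) holds for smooth forms on $S$ with compact support in $U$.

Let now $\pi$, $t'$ and a nonzero form $H$ on $S$ be given by the hypothesis. Since $\widetilde Y$ is compact, $H\le CH_0$. Enlarge $Z$ so that $\pi$ is an isomorphism over $U$, and so that $U$ has étale coordinates $z:U\to\mathbb C^p$, an algebraic frame of $S$, and an algebraic frame $e$ of the positive line bundle. Then $\omega=i\partial\bar\partial\varphi$ on $U$, with $\varphi=-\log|e|^2$. Let $\sigma$ be a section of a Hermitian line bundle on $X$ defining $Z$, and put $\psi=\log|\sigma|^2$.

*Step 2: an estimate near $Z$.* For every $\eta>0$,

$$\int_{X\setminus Z}e^{\eta\psi}\,|\partial\psi\cdot u|^2\,d\mu<\infty. \tag{2.7}$$

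Indeed, $g=\eta\log(|\sigma|^2+\varepsilon)$ satisfies $i\partial\bar\partial g\ge-C\omega$ uniformly in $\varepsilon\in(0,1)$. By (2.1) and (2.3), we have $\mathcal L(e^gH_0)\ge\frac12e^g|\partial g\cdot u|^2-C$ on $\Sigma$. Now use (2.6) and Fatou's lemma.

*Step 3: regularization.* Measure lengths with a smooth metric on $\widetilde Y$. By the Nullstellensatz, the vector fields $\partial/\partial z_j$, the functions $e^{\pm\varphi}$, the $H_0$-Gram matrix of the frame of $S$, its inverse, and their first derivatives are all $O(|\sigma|^{-N})$ for some $N$.

Put $U_\delta=U\cap\{\psi>a\log\delta\}$, with $a>0$ fixed and small. Let $y\in\mathbb C^p$, $|y|\le\delta$. A trajectory of $\sum y_j\,\partial/\partial z_j$ starting in $U_\delta$ has speed $O(\delta^{1-aN})$ as long as $|\sigma|$ has not dropped by half. Hence, for small $\delta$, translation by $y$ is defined on $U_\delta$, and it changes $e^\varphi$ and the Gram matrix by uniformly bounded factors.

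Let $\rho_\delta$ be a standard radial mollifier, positive on the open ball of radius $\delta$. Then
$$H_\delta=e^{-t'\varphi}\big((e^{t'\varphi}H)*\rho_\delta\big)$$
is smooth and $t'\omega$-psh on $U_\delta$, and $0\le H_\delta\le CH_0$ with $C$ independent of $\delta$.

*Step 4: reduction of the rank.* Take a smooth function $\chi:\mathbb R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$f_\delta=e^{\eta\psi}\chi(\psi-a\log\delta)^2,\qquad B_\delta=\{1\le\psi-a\log\delta\le2\}.$$
Where $f_\delta>0$, direct differentiation gives
$$f_\delta\,i\partial\bar\partial\log f_\delta\ge-C_0\eta\,f_\delta\,\omega-C\,\mathbf 1_{B_\delta}\,e^{\eta\psi}(\omega+i\partial\psi\wedge\bar\partial\psi),$$
with $C_0$ depending only on the metric used for $\sigma$. Fix $\eta>0$ with $C_0\eta\le(t-t')/2$. By (2.3),
$$\mathcal L(f_\delta H_\delta)\ge\tfrac{t-t'}2\,f_\delta|u|^2_{H_\delta}-C\,\mathbf 1_{B_\delta}\,e^{\eta\psi}\big(1+|\partial\psi\cdot u|^2\big).$$
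This remains true where $f_\delta$ attains its minimum $0$. On $B_\delta$ we have $e^{\eta\psi/2}\le C\delta^{a\eta/2}$. So Step 1 and (2.7), applied with $\eta/2$, give
$$\int f_\delta\,|u|^2_{H_\delta}\,d\mu\le C\delta^{a\eta/2}.$$

Let $c=\min(1,a\eta/4)$. The series $\sum\delta^{-c}f_\delta|u|^2_{H_\delta}$, taken over small $\delta=2^{-m}$, is integrable. Hence, for almost every $(u,w)$ over a point $x\in U$, each component $v=u_j$ satisfies $H_\delta(x)(v,v)=O(\delta^c)$ along this sequence. Extend $v$ as a constant in the frame. The function $x'\mapsto(e^{t'\varphi}H)(x')(v,v)$ is nonnegative and plurisubharmonic, so the mean value inequality yields

$$H(x')(v,v)=O(|x'-x|^c)\qquad\text{as }x'\to x. \tag{2.8}$$

The vectors $v\in S_x$ satisfying (2.8) form a linear subspace $S'_x$. We have
$$H(x')(v',v')\le2H(x')(v,v)+C|v'-v|^2,$$
and $c\le1$. Thus a nonzero $v$ lies in $S'_x$ exactly when $\log H$ has Lelong number at least $c$ at the point $(x,v)$ of the total space. By Siu's theorem [Siu74] and Chow's theorem, this condition defines an algebraic subset of the bundle of lines of $S$ over $\widetilde Y$. It is a proper subset because $H\ne0$. Over a dense Zariski open set, $S'$ is therefore an algebraic subbundle of smaller rank, and it carries $\mu$. This contradicts the choice of $S$. ∎

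## 3. Coupled Hermitian-Yang-Mills equations on surfaces

Let $X$ be a surface, and $\omega$ a Kähler form whose class lies in $N^1(X)_{\mathbb Q}$. Write $\Lambda$ for the contraction with $\omega$, so that $\Lambda\omega=2$, and $dV=\omega^2/2$. Fix $\alpha\in N^1(X)_{\mathbb Q}$ and represent it by its harmonic form, so that $\Lambda\alpha$ is constant. For a torsion free sheaf $\mathcal G$, put
$$\deg\mathcal G=\frac{c_1(\mathcal G\langle-\alpha\rangle)\cdot\omega}{\omega^2},\qquad q(\mathcal G)=\frac{2\,\mathrm{ch}_2(\mathcal G\langle-\alpha\rangle)}{\omega^2}.$$
Both are additive in exact sequences. Slopes, and the extreme Harder-Narasimhan slopes $\mu_{\max}$ and $\mu_{\min}$, refer to this degree.

**3.1. Proposition.** *Let $S$ be a vector bundle of rank $k$ and degree $-d$, and $S_0\subset S$ a nonzero subbundle. Let $a\in\mathbb R$, $b>0$ and $N=(d+ka)/b$. Assume that*

(i) *$\mu_{\max}(S)<a$, and $\mu_{\min}(S/S_0)>a$ if $S_0\ne S$;*

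(ii) *$q(S)+2ad+ka^2+Nb^2>0$;*

(iii) *either $P=G$, or $P=N^*$ and $N=1$.*

*Then $S_0$ carries a nonzero $\theta$-psh form, where $\theta=\alpha+(a+b)\omega$.*

*Proof.* Note that $N>0$ by (i). Suppose that there is no such form.

*Step 1: a smooth dual object.* Put $J=(T_X\otimes S_0)\oplus S_0$. Consider the convex cone of Hermitian tensors in $J\otimes\bar J$ generated by the $(u,w)\otimes\overline{(u,w)}$ with $u\in\Gamma$. By polarization it spans all Hermitian tensors, so it has nonempty interior. Interior points are positive definite. We claim that some smooth section $\Xi$ of this interior satisfies

$$\int_X\langle\mathcal L_\theta H,\Xi\rangle\,dV=0\qquad\text{for all smooth forms }H\text{ on }S_0. \tag{3.2}$$

Otherwise the Hahn-Banach theorem gives a distribution $\Psi$ that is positive on all smooth sections of the interior and vanishes on the kernel of the formal adjoint $\mathcal L_\theta^*$. Let $H$ be the $(w,w)$-block of $\Psi$, and let $\iota$ denote the inclusion of $S_0\otimes\bar S_0$ as the $(w,w)$-block. By (2.1), $\mathcal L_\theta^*\iota=\mathrm{Id}$. Thus $\Xi-\iota\mathcal L^*_\theta\Xi\in\ker\mathcal L_\theta^*$ for every $\Xi$, which gives $\Psi=\mathcal L_\theta H$. Then $H$ is a nonzero $\theta$-psh form, a contradiction.

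At each point, write the $(u,u)$-block of $\Xi$ as a finite sum $\sum_\lambda u^\lambda\otimes\bar u^\lambda$ with $u^\lambda\in\Gamma$. In $\omega$-orthonormal coordinates, $\sum_{\lambda,j}u^\lambda_j\otimes\bar u_j^\lambda$ is a smooth positive definite section of $S_0\otimes\bar S_0$. Equip $S_0$ with the inverse metric, and let $\phi:S_0\to S$ be the inclusion.

*Step 2: the differential system.* We seek a metric $H$ on $S$ and a real function $g$ such that the forms
$$A=(\alpha+a\omega)\otimes\mathrm{Id}-\Theta_{S,H},\qquad B=b\omega+i\partial\bar\partial g$$
satisfy

$$\Lambda A=\phi\phi^*,\qquad N\Lambda B=\operatorname{tr}(\phi\phi^*). \tag{3.3}$$

Here $\phi^*$ is taken with respect to the fixed metric on $S_0$ and the metric $e^gH$ on $S$.

These are the twisted quiver vortex equations of [AlG03] for two vertices $(S,H)$ and $(\mathcal O_X,e^{-g})$ and one arrow $\mathcal O_X\otimes S_0\to S$. The twisting bundle is $S_0$, the weights are $(1,N)$, and the parameters are $(2a+\Lambda\alpha,-2Nb)$. Put $\nu(S')=\deg S'-a\operatorname{rank}S'$. In this case, [AlG03, Theorem 3.1 and Remarks on stability in §2] gives a smooth solution provided that:

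- $\nu(S)=-Nb$;
- $\nu(S')<0$ for every nonzero saturated subsheaf $S'\subset S$;
- $\nu(S')<-Nb$ for every saturated subsheaf with $S_0\subset S'\subsetneq S$.

The first condition is the definition of $N$, and the other two are (i). So (3.3) has a solution.

*Step 3: the contradiction.* Use the metric $e^gH$ on $S$. Let $T$ be the Hermitian $\operatorname{End}S$-valued $(1,1)$-form such that
$$\operatorname{tr}(R\wedge T)=\sum_\lambda\widetilde R(u^\lambda)\,dV$$
for every $\operatorname{End}S$-valued $(1,1)$-form $R$. Explicitly, with $M_{jk}=\sum_\lambda\langle\,\cdot\,,u_k^\lambda\rangle u_j^\lambda$, its coefficients are
$$T_{1\bar1}=M_{22},\quad T_{2\bar2}=M_{11},\quad T_{1\bar2}=-M_{21},\quad T_{2\bar1}=-M_{12}.$$
In particular $\Lambda T=\phi\phi^*$.

Put $z^{\lambda\kappa}=u_1^\lambda\otimes u_2^\kappa-u_2^\lambda\otimes u_1^\kappa\in S\otimes S$, and let $\varsigma$ exchange the two factors. Expanding both sides gives
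$$(\operatorname{tr}T)^2=\sum_{\lambda,\kappa}|z^{\lambda\kappa}|^2\,dV,\qquad \operatorname{tr}(T^2)=\sum_{\lambda,\kappa}\langle z^{\lambda\kappa},\varsigma z^{\lambda\kappa}\rangle\,dV.$$
The sum of these two forms is always nonnegative. If the $u^\lambda$ are decomposable, each $z^{\lambda\kappa}$ has the form $v\otimes v'$, and then $\langle z^{\lambda\kappa},\varsigma z^{\lambda\kappa}\rangle=|\langle v,v'\rangle|^2\ge0$. In both cases of (iii) we obtain

$$\operatorname{tr}(T^2)+N^{-1}(\operatorname{tr}T)^2\ge0. \tag{3.4}$$

By (3.3), the Hermitian forms $A-T$ and $NB-\operatorname{tr}T$ are primitive. On a surface this implies
$$\operatorname{tr}\big((A-T)^2\big)+N^{-1}(NB-\operatorname{tr}T)^2\le0.$$
Now $R=A+B\otimes\mathrm{Id}$ equals $\theta\otimes\mathrm{Id}-\Theta_{S,e^gH}$. Expanding the squares and using (3.4), the Chern-Weil formula and (ii), we get
$$2\int_X\operatorname{tr}(R\wedge T)\ge\int_X\big(\operatorname{tr}(A^2)+NB^2\big)=\big(q(S)+2ad+ka^2+Nb^2\big)\int_X\omega^2>0.$$

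On the other hand, apply (3.2) to the restriction of $e^gH$ to $S_0$. The first term of (2.1) is nonnegative, and curvature decreases in subbundles in the sense of Nakano. Hence $\int_X\operatorname{tr}(R\wedge T)\le0$, a contradiction. ∎

The bundle $S_0$ itself may fail to satisfy (ii). We use the Harder-Narasimhan filtration to find a suitable $S$ containing it.

**3.5. Proposition.** *Assume that $E\langle\alpha\rangle$ is nef and that $\deg F\ge-1$. Let $t>\gamma$ if $P=G$, and $t>1$ if $P=N^*$. Then every nonzero subbundle $S_0\subset F$ carries a nonzero $(\alpha+t\omega)$-psh form.*

*Proof.* Let $S\subset F$ be a saturated subsheaf of rank $k$ and degree $-d$. It is locally free, and it contains $S_0$ as a subbundle whenever it contains $S_0$. The map $E\to S^*$ is surjective outside a finite set, so $S^*\langle\alpha\rangle$ is nef. Thus $\mu_{\max}(S)\le0$ and $d\ge0$.

The Segre number $c_1^2-c_2=\frac12(c_1^2+2\,\mathrm{ch}_2)$ of $S^*\langle\alpha\rangle$ is nonnegative. With the Hodge index theorem, this gives

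$$q(S)\ge-d^2,\qquad\text{and}\qquad q(S)\ge0\ \text{ if }k=1. \tag{3.6}$$

Degrees of subsheaves of $F$ form a discrete set bounded above, so the maxima below are attained.

*Case $P=G$.* Among the saturated subsheaves of $F$ containing $S_0$, let $S_1$ have maximal degree $-d_1$. Then $0\le d_1\le1$, and all Harder-Narasimhan slopes of $S_1/S_0$ are nonnegative. Let $S/S_0$ be the part of its Harder-Narasimhan filtration with slopes $>\gamma$.

The graded pieces of $S_1/S$ have ranks $k_j$ and slopes $\mu_j\in[0,\gamma]$. Bogomolov's inequality $2k_j\,\mathrm{ch}_2\le c_1^2$ for semistable torsion free sheaves [HuL10, Theorem 3.4.1] and the Hodge index theorem give
$$q(S_1/S)\le\sum k_j\mu_j^2\le\gamma\deg(S_1/S)=\gamma(d-d_1).$$
By (3.6) applied to $S_1$, it follows that $q(S)\ge-d_1^2-\gamma(d-d_1)$. If $k\ge2$, then since $d\ge d_1$,
$$q(S)+2\gamma d+k\gamma^2\ \ge\ -d_1^2+2\gamma d_1+2\gamma^2\ \ge\ 0.$$
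The last inequality holds because the expression is concave in $d_1$, positive at $d_1=0$, and zero at $d_1=1$. If $k=1$, the left hand side is nonnegative by (3.6). Proposition 3.1 now applies with $a=\gamma$ and $b=t-\gamma$.

*Case $P=N^*$.* Choose a saturated $S\supset S_0$ that maximizes $a=(t-d)/(k+1)$, and has least rank among the maximizers. Comparison with $F$ gives $a>0$. If $S_0\subset S'\subsetneq S$ is saturated, of rank $k'$ and degree $-d'$, then $t-d'<a(k'+1)$. This means $\deg(S/S')>a(k-k')$, so (i) holds. Take $b=d+ka$. Then $N=1$ and $a+b=t$, and (ii) follows from $q(S)+b^2\ge b^2-d^2>0$. ∎

*Proof of Theorem 1.4 (a) and of the upper bounds in (b).* Let $\omega\in c_1(E)$ be a positive curvature form of $\det E$. Let $t=\gamma$ if $P=G$, and $t=1$ if $P=N^*$. We check the condition of Theorem 2.5.

If $Y$ is a curve, the pull-back of $E$ to its normalization is ample, hence Griffiths positive [Ume73], [CaF90]. On a curve the two notions of positivity agree. So the condition holds, even with $t'<0$.

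If $Y=X$, choose a sequence of point blow-ups $\pi:\widetilde X\to X$ on which $S$ extends to a subbundle of $\pi^*F$. Choose a rational $\varepsilon>0$ such that $E\langle-\varepsilon c_1(E)\rangle$ is ample. There is a small effective exceptional $\mathbb Q$-divisor $D$ such that $\widetilde\omega=\pi^*c_1(E)-D$ is ample and $\widetilde\omega^2\ge(1-r\varepsilon)c_1(E)^2$.

Proposition 3.5 applies to $\pi^*E$, with polarization $\widetilde\omega$ and $\alpha=-\varepsilon\pi^*c_1(E)$. It gives a nonzero psh form on $S$ for the class
$$\alpha+(t+\tfrac\varepsilon2)\,\widetilde\omega=(t-\tfrac\varepsilon2)\,\pi^*c_1(E)-(t+\tfrac\varepsilon2)\,D.$$
Since $D$ is effective, $S$ also carries a nonzero $(t-\frac\varepsilon2)\pi^*\omega$-psh form. ∎

*Proof of Theorem 1.5 (a) and (b).* We check the condition of Theorem 2.5 with $t=0$ and the same $\omega$. Curves have been treated above. If $Y=X$ and $S$ has rank one, then on a suitable blow-up $S^*\langle-\varepsilon\pi^*\omega\rangle$ is nef, hence pseudoeffective. This gives the required form.

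There remains $S=F$. Take $\alpha=0$, so that $k=2$, $d=1$ and $q(F)=1-2c_2/c_1^2$. Below, $\varepsilon>0$ is small.

In case (a) we have $q(F)>0$ and $\mu_{\max}(F)<0$. Proposition 3.1 applies with $S_0=S=F$, $a=-2\varepsilon$ and $b=\varepsilon$. It gives a nonzero $(-\varepsilon\omega)$-psh form.

In case (b) we have $q(F)>\frac13$. Suppose first that $\mu_{\max}(F)<-\frac13$. Take $a=-\frac13-\varepsilon$ and $b=1+2a$, so that $N=1$ and $a+b=-3\varepsilon$. At $\varepsilon=0$, condition (ii) reads $q(F)>\frac13$, so Proposition 3.1 applies.

Otherwise $F$ has a saturated subsheaf $S'$ of rank one and degree $\ge-\frac13$. The line bundle $Q=S'^*$ is nef, and $K=(F/S')^*$ has class $c_1(E)-c_1(Q)$. Hence $K\cdot\omega>0$ and $K^2\ge\frac13c_1(E)^2>0$, so $K$ is big. Then $K^*$ carries a nonzero $(-\varepsilon\omega)$-psh form, which we pull back by $F\to K^*$. ∎

**3.7. Remark.** By Theorem 1.5 (a), a surface with ample cotangent bundle and positive signature has a Hermitian metric of negative holomorphic bisectional curvature. We do not claim that this metric is Kähler.

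## 4. Optimality of the constants

We use the standard properties of $\mathbb Q$-twisted bundles [Laz04, §6.2]. By a *cover* we mean a finite surjective morphism from a projective manifold.

**4.1. Lemma.** *Let $E_0$ be a nef $\mathbb Q$-twisted bundle of rank two with $\delta=c_1(E_0)$ ample, and let $t>0$. Assume that $E_0\langle t\delta\rangle$ does not become $P$-positive on any cover. Then for all $r\ge2$ and $t'<t$, some cover has an ample vector bundle $E$ of rank $r$ with $\tau_P(E)>t'$.*

*Proof.* Let $\varepsilon>0$ be rational. On a Bloch-Gieseker cover [Laz04, Theorem 4.1.10], the sum $E=E_0\langle\varepsilon\delta\rangle\oplus\mathcal O\langle\varepsilon\delta\rangle^{\oplus(r-2)}$ is represented by a genuine vector bundle. It is ample, with $c_1(E)=(1+r\varepsilon)\delta$. As $P$-positivity passes to quotients, $\varepsilon+(1+r\varepsilon)\tau_P(E)\ge t$. Take $\varepsilon$ small. ∎

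For $P=N^*$, we twist the example of [LSY13], [Dem22]. Let $M$ be a compact two-dimensional ball quotient, and $E_0=\Omega^1_M\langle-K_M/3\rangle$. The hyperbolic metric makes $E_0$ Griffiths semipositive, hence nef. We have $\delta=K_M/3$ and $E_0\langle\delta\rangle=\Omega^1_M$.

For any cover $f:X\to M$, the differential $df$ is a nonzero section of $\Omega_X^1\otimes f^*T_M$. By Nakano's vanishing theorem, $f^*T_M$ is not Nakano negative. So Lemma 4.1 applies with $t=1$, which proves $\sup\tau_{N^*}=1$. The bundle $\Omega_M^1$ has $c_1^2=3c_2$, so Theorem 1.5 (b) is optimal as well.

For $P=G$ a new construction is needed. As in Mumford's example [Laz04, Example 1.5.2], it starts from flat unitary bundles whose symmetric powers are stable.

Fix $1\le p<n$ and write $y=(y',y'')\in\mathbb C^p\times\mathbb C^{n-p}$. Let $\beta=|y'|^2$, regarded as a random variable on the unit sphere of $\mathbb C^n$. Put $\Phi(c)=\mathbb E\,(c-\beta)_+$.

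**4.2. Proposition.** *Let $t>0$ and $s=1+2t$. Assume that*

$$\int_0^1\Phi(c)\,dc<\frac12\Big(\Phi\Big(\frac ts\Big)+\Phi\Big(\frac{t+1}s\Big)\Big). \tag{4.3}$$

*Then some $n$-dimensional projective manifold has a bundle $E_0$ satisfying the hypotheses of Lemma 4.1 for $P=G$ and this $t$.*

*Proof.* Choose rational numbers $\kappa'<\kappa$ strictly between the two sides of (4.3).

*Step 1: construction.* Choose a smooth projective curve $C$ of large genus and a representation $\pi_1(C)\to SU(2)\times SU(n)$ with dense image. Let $V$ and $W$ be the associated flat bundles, of ranks $2$ and $n$. Let $X_0=\mathbb P(W)$ be the bundle of hyperplanes, and $\omega_W\ge0$ the curvature of $\mathcal O(1)$.

On a coordinate disc $\{|z|<2\}\subset C$, fix flat unitary frames $(e_0,e_1)$ of $V$ and $(y_1,\dots,y_n)$ of $W$. The $y_j$ are homogeneous coordinates on the fibres of $X_0$.

Let $f:C_m\to C$ be a cyclic cover of degree $m$, totally ramified over $z=0$ and over one point outside the disc. It has a local coordinate $\zeta$ with $\zeta^m=z$. Let $X$ be the blow-up of $X_0\times_CC_m$ along $\{\zeta=0,\ y'=0\}$. Write $D$ for the exceptional divisor, $\varpi:X\to C_m$ for the projection, and $\mathfrak f$ for the class of a fibre of $\varpi$.

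Let $V'\subset V$ be the locally free subsheaf on $X$ that equals $V$ outside $D$ and equals $\mathcal O\,e_0\oplus\mathcal O(-D)\,e_1$ over the disc. Put
$$E'=V'\otimes\mathcal O(1),\qquad E_0=E'\langle\kappa\mathfrak f\rangle.$$
We show that $E_0$ has the required properties when $m$ is large.

*Step 2: nefness.* Let $\mathcal E_k\subset f^*(S^kV\otimes S^kW)$ be the subsheaf that is everything outside $\zeta=0$, and has the local basis
$$\zeta^{(i-j)_+}\,e_0^{k-i}e_1^i\,y^\lambda,\qquad0\le i\le k,\quad|\lambda|=k,\quad j=\lambda_1+\dots+\lambda_p.$$
These elements are sections of $S^kE'$ and generate it. Hence $\varpi^*\mathcal E_k\to S^kE'$ is surjective.

The ordinary slope of $\mathcal E_k$ is minus the average of $(i-j)_+$. It is independent of $m$ and at least $-k$. As $k\to\infty$, the pair $(i/k,j/k)$ converges in law to $(c,\beta)$, with $c$ uniform on $[0,1]$ and independent of $\beta$. So we can fix $k$ such that this slope exceeds $-k\kappa'$.

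The bundle $S^kV\otimes S^kW$ is irreducible unitary flat, hence stable of degree $0$ [NaS65]. The maximal destabilizing subsheaf of $\mathcal E_k$ is Galois invariant. If it is proper, its saturation in $f^*(S^kV\otimes S^kW)$ is the pull-back of a proper subbundle, so it has degree at most $-m$. This is impossible when $m>k\operatorname{rank}\mathcal E_k$.

For such $m$, the bundle $\mathcal E_k$ is semistable, so its twist by a class of degree $k\kappa'$ is nef [Laz04, Theorem 6.4.15]. Therefore $E'\langle\kappa'\mathfrak f\rangle$ is nef. Its first Chern class is nef, and it is $\varpi$-ample because $\det E'=\mathcal O(2)(-D)$ over the disc. Adding $2(\kappa-\kappa')\mathfrak f$, we see that $\delta=c_1(E_0)$ is ample. Clearly $E_0$ is nef.

*Step 3: a limit metric.* Suppose that, for infinitely many $m$, the bundle
$$E_0\langle t\delta\rangle=V'\big\langle s\big(c_1(\mathcal O(1))+\kappa\mathfrak f\big)-tD\big\rangle$$
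is Griffiths positive on some cover of $X$. Let $\omega_C\ge0$ be a form on $C$ of integral $2\pi$ that vanishes on the disc. Let $\sigma_D$ be a section defining $D$.

Take the corresponding metric on the pull-back of $V'^*$. Multiply it by $|\sigma_D|^{2t}$, pull it back by $V^*\to V'^*$, and sum over the sheets of the generically finite map to $X_0$. We obtain a nonzero bounded form $H_m$ on $V^*$ over $X_0$. It is $s(\omega_W+\frac\kappa m\omega_C)$-psh outside an algebraic set, hence everywhere. In the frame $(v_0,v_1)$ dual to $(e_0,e_1)$, it satisfies

$$H_m(v_i,v_i)\le K_m\big(|z|^{2/m}+|y'|^2/|y|^2\big)^{t+i},\qquad i=0,1,\quad|z|\le1, \tag{4.4}$$

for some constant $K_m$. Normalize $H_m$ so that its supremum on the unit vectors of $V^*$ is $1$.

Consider the functions $\log(H_m(v,v)/|v|^2)$ on the flat $\mathbb P^1\times\mathbb P^{n-1}$-bundle $\mathbb P(V)\times_CX_0$. They are quasi-psh with respect to $\omega_V+s\omega_W+\frac{s\kappa}m\omega_C$, where $\omega_V$ is defined like $\omega_W$. A subsequence converges in $L^1$ to an $(\omega_V+s\omega_W)$-psh function $\log h$, with $\sup h=1$.

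The forms $\omega_V$ and $\omega_W$ vanish along the flat leaves, so $h$ and $h^2$ are subharmonic along them. Their fibre integrals are subharmonic on $C$, hence constant. Thus both $h$ and $h^2$ are harmonic on almost every leaf, and $h$ is constant along the leaves. It defines an $L^2$ function on $\mathbb P^1\times\mathbb P^{n-1}$ that is invariant under a dense subgroup of $SU(2)\times SU(n)$. Therefore $h=1$.

*Step 4: comparison of two growth rates.* Let $U_m\le1$ be the function on $C$ obtained by averaging $\frac12\operatorname{tr}H_m$ over the fibres of $X_0$. Sums of log-subharmonic functions are log-subharmonic, so
$$i\partial\bar\partial\log U_m+\tfrac{s\kappa}m\,\omega_C\ge0.$$
By Step 3 and the concavity of the logarithm, $\log U_m\to0$ in $L^1(C)$. In particular, its mean on the circle $|z|=1$ tends to $0$.

The measure $i\partial\bar\partial\log U_m$ has mass at most $2\pi s\kappa/m$ on the disc. For fixed $x>0$, Jensen's formula therefore gives

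$$\max_{|z|^2=e^{-mx}}U_m\ \ge\ e^{-s\kappa x-o(1)}\qquad(m\to\infty). \tag{4.5}$$

In the other direction, $u_i(\zeta,y)=|y|^{2s}H_m(\zeta^m,[y])(v_i,v_i)$ is log-plurisubharmonic and at most $|y|^{2s}$. If $y''\ne0$, then (4.4) shows that $u_i(\zeta,\zeta y',y'')=O(|\zeta|^{2(t+i)})$ as $\zeta\to0$. The maximum principle on $|\zeta|\le1$ yields
$$u_i(\zeta,\zeta y',y'')\le|\zeta|^{2(t+i)}|y|^{2s}.$$
Replace $y'$ by $y'/\zeta$, and take $|y|=1$ and $|\zeta|^2=e^{-x}$. This bounds $H_m(v_i,v_i)$ by $e^{-(t+i)x}(1+\beta(e^x-1))^s$, independently of $m$. Together with (4.5), we get
$$e^{-s\kappa x}\le\frac12\sum_{i=0}^1\mathbb E\,\min\Big\{1,\ e^{-(t+i)x}\big(1+\beta(e^x-1)\big)^s\Big\}\qquad\text{for all }x>0.$$
Both sides equal $1$ at $x=0$. Comparing their right derivatives there gives
$$s\kappa\ge\frac12\sum_{i=0}^1\mathbb E\,(t+i-s\beta)_+=\frac s2\Big(\Phi\Big(\frac ts\Big)+\Phi\Big(\frac{t+1}s\Big)\Big).$$
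This contradicts the choice of $\kappa$. ∎

*End of the proof of Theorems 1.4 and 1.5.* Take $n=2$ and $p=1$. Then $\beta$ is uniform on $[0,1]$, and $\Phi(c)=c^2/2$ there. Since $t/s=\frac12-\frac1{2s}$ and $(t+1)/s=\frac12+\frac1{2s}$, condition (4.3) reads
$$\tfrac16<\tfrac18\,(1+s^{-2}).$$
This means $s<\sqrt3$, that is, $t<\gamma$. By Lemma 4.1, $\sup\tau_G=\gamma$ in every rank $r\ge2$.

For rational $t\in(0,\gamma)$, the bundle $E=E_0\langle t\delta\rangle$ is represented on a cover by an ample vector bundle of rank two that is not Griffiths positive. Nefness of $E_0$ gives $c_2(E_0)\le\delta^2$, so
$$4c_2(E)-c_1(E)^2=4c_2(E_0)-\delta^2\le3s^{-2}c_1(E)^2.$$
As $t\to\gamma$, we obtain $\limsup c_2(E)/c_1(E)^2\le\frac12$. Hence the constant $2$ in Theorem 1.5 (a) is optimal. ∎

*Proof of Theorem 1.6.* Take $n=2p$. Then $\beta$ has mean $\frac12$ and variance $\frac1{4(n+1)}$, so
$$\int_0^1\Phi(c)\,dc=\tfrac12\,\mathbb E\,(1-\beta)^2=\frac{n+2}{8(n+1)}.$$
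Since $\Phi(c)\ge(c-\frac12)_+$, the right hand side of (4.3) is at least $\frac1{4s}$. Thus (4.3) holds for $s<\frac{2(n+1)}{n+2}$, that is, for $t<\frac n{2(n+2)}$. Apply Lemma 4.1. The upper bound $1$ is that of [Ber09], [MoT07]. ∎

**4.6. Remarks.** (a) The bound of Theorem 1.6 exceeds $\gamma$ for $n\ge6$. The exact supremum of $\tau_G$ for $n\ge3$ is left open. Theorem 2.5 holds in all dimensions, but Proposition 3.1 relies on the sign of the square of a primitive $(1,1)$-form on a surface.

(b) The suprema in Theorem 1.4 are taken over all surfaces. On a given surface, such as $\mathbb P^2$, they might be smaller.

(c) We do not prove long time existence for the systems of [Dem21] and [Dem22]. Their solutions force positivity of the twisted bundle. By Theorem 1.4 (b), no choice of right hand sides can therefore continue them, for all ample bundles on surfaces, to a fixed exponent below $1$ in the dual Nakano case or below $\gamma$ in the Griffiths case.
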